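\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\kb}{\bar{k}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}

\begin{document}

\title[Exceptional polynomials and derangements]
{The classification of exceptional polynomials with applications to
derangements and value sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{exceptional polynomial, permutation polynomial, derangement,
monodromy group, value set}

\subjclass[2020]{11T06, 12F10, 20B15, 14H30}


\begin{abstract}
We complete the classification of exceptional polynomials over finite
fields by settling the case where the degree is a power of the
characteristic. More generally, we determine all indecomposable
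polynomials of such degree whose monodromy group is affine. We then prove
an analog of the Boston--Shalev conjecture for polynomial maps. Outside
two explicit families, an indecomposable polynomial over a field that is
large compared to the degree either is a bijection or misses a fixed
positive proportion of the field. The proportion depends on neither the
degree nor the characteristic.
\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Fulman and Guralnick \cite{FG1, FG2} proved the Boston--Shalev conjecture:
the proportion of derangements in a transitive finite simple group is
bounded away from zero. One of their motivations was the size of the image
of a map between varieties over a finite field. Even for polynomials, two
obstacles separate their theorem from that application. The image is
governed by a single coset of the monodromy group, and a coset may contain
no derangements at all \cite[\S7]{FG1}. Moreover the monodromy group may
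be affine, and then results on simple groups do not apply. We remove both
obstacles for polynomials.

Let $k$ be a perfect field of characteristic $p>0$. Let $f \in k[X]$ have
degree $n>1$ and be separable, meaning that $f' \ne 0$. Let $A$ and $G$ be
the Galois groups of $f(X)-t$ over $k(t)$ and $\kb(t)$, acting on the set
$\Omega$ of roots. Then $G$ is a transitive normal subgroup of $A$, and $A$
is primitive if and only if $f$ is indecomposable over $k$. Two polynomials
are \emph{equivalent} over a field if they differ by composition on both
sides with linear polynomials over that field.

If $k=\F_q$, then $A/G$ is generated by the Frobenius coset $G\phi$. Let
$\delta(f)$ be the proportion of derangements in $G\phi$. Then \cite{C1}
\begin{equation} \label{cheb}
|f(\F_q)| = (1-\delta(f))\,q + O_n(\sqrt q).
\end{equation}
A polynomial is \emph{exceptional} if it permutes infinitely many finite
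extensions of $\F_q$. For separable $f$ this means that $\delta(f)=0$. A
composition is exceptional if and only if its factors are, and every
permutation polynomial of degree at most $q^{1/4}$ is exceptional; see
\cite{Z}. The study of these polynomials goes back to Dickson \cite{Di}.
The work closest to ours is the following.

\begin{enumerate}
\item Fried, Guralnick and Saxl \cite{FGS} showed that a separable
indecomposable exceptional polynomial is of one of three kinds. Either
$n \ne p$ is prime and $f$ is equivalent to a monomial or a Dickson
polynomial; or $p \le 3$ and $n=p^d(p^d-1)/2$ with $d \ge 3$ odd; or $n$ is
a power of $p$ and $A$ is affine.
\item Polynomials of the second kind were found in \cite{Mu, CM, LZ}. They
were classified by Guralnick, Rosenberg and Zieve \cite{GZ, GRZ}.
\item The known polynomials of the third kind are the subadditive
polynomials of Cohen \cite{C2} and a family with dihedral point stabilizer
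discovered by Guralnick and M\"uller \cite{GM}; see also \cite{Z}. The
analysis in \cite{GM} assumes that the fixed field of the translation
subgroup is rational. Whether there are other examples was left open in
\cite{GM, GZ, Z}. The affine groups of degree $p^e$ were likewise left
undetermined in the study of monodromy groups of polynomials by Guralnick
and Saxl \cite{GS}.
\item Guralnick and Wan \cite{GW} showed that if $p \nmid n$, then
$\delta(f)=0$ or $\delta(f) \ge 1/6$. There is no such gap in general,
since $\delta(X^n-X^{n-1})=1/n$ when $\F_n \subseteq \F_q$.
\end{enumerate}

Two families appear in our first result. A polynomial is
\emph{subadditive} if it has the form $Xg(X)^m$, where $p \nmid m$,
$g(0) \ne 0$ and $Xg(X^m)$ is additive. Let $D_j$ be the Dickson
polynomial, defined by $D_j(y+z,yz)=y^j+z^j$. For $s>2$ a power of $p$ and
$a \ne 0$, put
\[
F_{s,a}(X) = aR^s+R-2aX^s-aX\,D_{s-1}(R,aX^{s+1}), \qquad R=aX^s+X-1 .
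\]
This polynomial has degree $s^2$. It gives the dihedral examples mentioned
above in a form that is uniform in $p$.

\begin{theorem} \label{A}
Let $f \in \F_q[X]$ be separable and indecomposable, of degree a power of
$p$. Then $f$ is exceptional if and only if it is equivalent over $\F_q$ to
one of the following.
\begin{enumerate}
\item A subadditive polynomial $Xg(X)^m$, where $g \in \F_q[X]$ has no root
in $\F_q$.
\item $F_{s,a}$, where $a \in \F_q^*$ is not an $(s-1)$th power in $\F_q$.
\end{enumerate}
\end{theorem}

Together with \cite{FGS, GZ, GRZ}, this determines all exceptional
polynomials. The list is tabulated in Section \ref{exc}. We deduce Theorem
\ref{A} from a result in which exceptionality plays no part.

\begin{theorem} \label{B}
Let $f \in k[X]$ be separable and indecomposable, of degree $n=p^e$, and
suppose that $A$ is affine. Let $H$ be a point stabilizer in $G$. Then one
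of the following holds.
\begin{enumerate}
\item $H$ is cyclic, and $f$ is equivalent over $\kb$ to a subadditive
polynomial.
\item $G$ is doubly transitive, and $f$ is equivalent over $\kb$ to
\[ X^n+X^{n-1}+\sum_{j=1}^{e-1}a_jX^{n-p^j} \]
for some $a_j \in \kb$.
\item $n=s^2>4$, $H$ is dihedral of order $2(s+1)$, and $f$ is equivalent
over $\kb$ to $F_{s,a}$ for some $a \in \kb^*$.
\end{enumerate}
\end{theorem}

The next result is the analog for polynomials of the Boston--Shalev
conjecture. It identifies the reason for the failure of the
Guralnick--Wan gap when $p$ divides $n$.

\begin{theorem} \label{C}
There is an absolute constant $\delta_0>0$ with the following property. Let
$f \in \F_q[X]$ be separable and indecomposable, with
$0<\delta(f)<\delta_0$. Then $n$ is a power of $p$, and $f$ is equivalent
over $\bar{\F}_q$ to a polynomial in part (1) or (2) of Theorem \ref{B}.
\end{theorem}

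Both families contain polynomials for which $\delta(f)$ is positive and
arbitrarily small; see the remark at the end of the paper. A composition
takes no more values than any of its factors, so \eqref{cheb} gives:

\begin{cor} \label{D}
Let $q$ be sufficiently large in terms of $n$. Suppose that a polynomial of
degree $n$ over $\F_q$ takes more than $(1-\delta_0/2)q$ values. Then each
of its indecomposable factors is exceptional, or is equivalent over
$\bar{\F}_q$ to a polynomial in part (1) or (2) of Theorem \ref{B}.
\end{cor}

The main idea is to apply the genus zero condition to each induced
constituent of the permutation character separately. This forces $H$ to
have the same orbits on the characters of the translation group as an
inertia group at infinity. The proof of Theorem \ref{B} does not use the
classification of finite simple groups. Theorems \ref{A} and \ref{C} depend
on it through the results that we quote. We do not compute $\delta_0$.

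The paper is arranged as follows. Section \ref{cosets} collects facts about
fixed points in cosets and about inertia groups. Section \ref{affine}
proves Theorem \ref{B}. Section \ref{exc} descends to $\F_q$, proves
Theorem \ref{A}, and tabulates the exceptional polynomials. Section
\ref{classical} bounds the proportion of derangements in cosets of the
relevant simple groups. These bounds are combined with Theorem \ref{B} in
Section \ref{values} to prove Theorem \ref{C}.

\section{Cosets and Inertia Groups} \label{cosets}

Let $N$ be a transitive group on $\Omega$, and let $\gamma$ be a
permutation normalizing $N$. Write $\delta(N\gamma)$ for the proportion of
derangements in $N\gamma$, and $\chi(h)$ for the number of fixed points of
$h$. We always choose the representative $\gamma$ to fix a given point
$\omega$.

We use the coset form of Burnside's Lemma (\cite[\S13]{FGS},
\cite[\S2]{FG1}). If $\gamma$ normalizes a group $M$, then the average of
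$\chi$ over $M\gamma$ is the number of $\gamma$-stable $M$-orbits.

\begin{lemma} \label{second}
Let $\beta$ be the proportion of elements of $N_\omega\gamma$ that have a
second fixed point.
\begin{enumerate}
\item $1-\delta(N\gamma)$ is the average of $1/\chi$ over $N_\omega\gamma$.
Hence $\beta/2 \le \delta(N\gamma) \le \beta$.
\item $\delta(N\gamma)>0$ if and only if $\gamma$ stabilizes an
$N_\omega$-orbit other than $\{\omega\}$.
\item If $\delta(N\gamma)>0$ and $\gamma$ stabilizes exactly $\rho$ orbits
of $N_\omega$ on $\Omega^2$, then $\delta(N\gamma) \ge 1/(2\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), sum $1/\chi(h)$ over the pairs consisting of an element
$h \in N\gamma$ and a fixed point of $h$. Part (2) follows from (1) and
Burnside's Lemma. In (3), the function $\chi-1$ on $N_\omega\gamma$ has mean
at least $1$ and mean square at most $\rho$. So $\beta \ge 1/\rho$ by the
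Cauchy--Schwarz inequality.
\end{proof}

Now let $I \le G$ be an inertia group over $t=\infty$. Then $I$ is
transitive on $\Omega$. It is the semidirect product of a normal
$p$-subgroup $P$ and a cyclic $p'$-group $T$. Since the place $t=\infty$ is
rational, $A=GN_A(I)$. We write $n_\ell$ for the $\ell$-part of $n$.

\begin{lemma} \label{cycles}
Let $\ell$ be a prime.
\begin{enumerate}
\item If $\ell \ne p$, then $T$ contains an $\ell$-element all of whose
cycles on $\Omega$ have length at least $n_\ell$.
\item If an affine map permutes $\F_\ell^d$ in a single cycle, then
$d \le 1$ or $\ell^d=4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbits of $P$ have the same $p$-power length, and $T$ permutes them
transitively. This gives (1). In (2) the map is represented by a unipotent
matrix of size $d+1$ and order $\ell^d$. Hence $\ell^{d-1}<d+1$.
\end{proof}

\section{Polynomials with Affine Monodromy Group} \label{affine}

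Subsection \ref{prelim} contains the main argument. The three cases of
Theorem \ref{B} are treated in Subsections \ref{cyc}, \ref{trans} and
\ref{dih}.

\subsection{Preliminaries} \label{prelim}

Let $E$ be the splitting field of $f(X)-t$ over $\kb(t)$, and let $Z$ be
the smooth projective curve with function field $E$. Fix a root $x$, with
stabilizer $H$ in $G$. Assume that $A$ is primitive and affine, with
translation group $V$ of exponent $\ell$. Then $G=V \rtimes H$. By
Clifford's theorem, $\Lambda=\mathrm{Hom}(V,\F_\ell)$ is a completely
reducible $H$-module, and it is faithful.

For $0 \ne \lambda \in \Lambda$, let $H_\lambda$ be the stabilizer of
$\lambda$. Define a homomorphism $\tilde\lambda: VH_\lambda \to \F_\ell$ by
$\tilde\lambda(vh)=\lambda(v)$, and put
\[
Y=Z/V, \qquad Y_\lambda=Z/VH_\lambda, \qquad X_\lambda=Z/\ker\tilde\lambda .
\]

Let $J$ be the rational Tate module of the Jacobian of $Z$ at a prime other
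than $p$, with scalars extended to $\mathbb{C}$. For each $K \le G$, the
fixed space $J^K$ has dimension twice the genus of $Z/K$. This standard way
of comparing genera is developed in \cite{KR, Gu2}.

\begin{lemma} \label{key}
Each $X_\lambda$ has genus $0$, and $X_\lambda \to Y_\lambda$ is ramified
at every point over $t=\infty$. Consequently $Y_\lambda$ has exactly one
point over $\infty$ if $\ell=p$, and at most two such points otherwise.
\end{lemma}

\begin{proof}
Fix a nontrivial character $\psi$ of $\F_\ell$. The functions
$\psi\circ\lambda$ form a basis of the space of functions on $V$, so
\[
\mathrm{Ind}_H^G\, 1 = 1+\sum_\lambda
\mathrm{Ind}_{VH_\lambda}^G (\psi\circ\tilde\lambda).
\]
Here $\lambda$ runs over representatives of the nonzero $H$-orbits.

The curve $Z/H$ is the $x$-line, so $J^H=0$. By Frobenius reciprocity,
$\psi\circ\tilde\lambda$ does not occur in the restriction of $J$ to
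$VH_\lambda$. This holds for every nonzero multiple of $\lambda$ as well.
So $\ker\tilde\lambda$ and $VH_\lambda$ have the same fixed space on $J$,
and $X_\lambda$ and $Y_\lambda$ have the same genus.

Every inertia group $I$ over $\infty$ is transitive on $\Omega$. Hence it
fixes no nonzero vector in
$\mathrm{Ind}_{VH_\lambda}^G(\psi\circ\tilde\lambda)$. By Mackey's formula,
$\tilde\lambda$ is nontrivial on $I \cap VH_\lambda$. This proves the claim
about ramification.

By the Riemann--Hurwitz formula, a ramified separable cover between curves
of equal genus exists only in genus $0$. Finally, an automorphism of
$\mathbb{P}^1$ of prime order $\ell$ has one fixed point if $\ell=p$, and
two otherwise.
\end{proof}

For the rest of this section, $\ell=p$. The group $H$ acts faithfully on
$Y$. Fix a point $P_0$ of $Y$ over $\infty$, let $C \le H$ be its
stabilizer, and put $m=|C|$.

\begin{lemma} \label{orbits}
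The group $C$ is cyclic of order prime to $p$. It acts regularly on each
nonzero $H$-orbit in $\Lambda$.
\end{lemma}

\begin{proof}
Since $Y_\lambda=Y/H_\lambda$ has only one point over $\infty$, we have
$H=CH_\lambda$. So $C$ and $H$ have the same orbits on $\Lambda$, and hence
the same submodules. Thus $\Lambda$ is a faithful completely reducible
$C$-module, and $O_p(C)=1$. As $C$ is an inertia group, it is therefore
cyclic of order prime to $p$.

The group $\Gamma=\Aut(E/k(x))$ acts irreducibly on $\Lambda$, because $A$
is primitive. It permutes the points of $Y$ over $\infty$, and $H$ is
transitive on them. So $\Gamma=HN_\Gamma(C)$. If $1 \ne C_1 \le C$, then
the fixed space of $C_1$ on $\Lambda$ is invariant under $N_\Gamma(C)$. It
is a $C$-submodule, and so is also invariant under $H$. It is a proper
subspace, and therefore it is zero.
\end{proof}

In particular, $Y \to Y_\lambda$ is unramified over $\infty$.

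\begin{lemma} \label{additive}
There is an $H$-equivariant additive map $\lambda \mapsto z_\lambda$ from
$\Lambda$ to $E$ such that
\begin{enumerate}
\item $vz_\lambda=z_\lambda+\lambda(v)$ for all $v \in V$; and
\item $u_\lambda:=z_\lambda^p-z_\lambda$ has only simple poles on $Y$.
\end{enumerate}
The map is unique if $m>1$. For $\lambda \ne 0$, the function $u_\lambda$
generates $\kb(Y_\lambda)$, and its poles on $Y$ are exactly the points
over $\infty$.
\end{lemma}

\begin{proof}
Let $M$ be the set of $z \in E$ such that $vz-z \in \F_p$ for all $v \in V$,
and such that the function $z^p-z$ on $Y$ has no multiple pole. This is an
$\F_pH$-module. Sending $z$ to the map $v \mapsto vz-z$ gives an
$H$-homomorphism $M \to \Lambda$. Its kernel is $\kb$, because a pole of
$z \in \kb(Y)$ is a pole of $z^p-z$ of order at least $p$.

Let $\lambda \ne 0$. By Lemma \ref{key}, $X_\lambda$ has a coordinate $z$
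with $gz=z+\tilde\lambda(g)$ for all $g \in VH_\lambda$. Then $z^p-z$
generates $\kb(Y_\lambda)$, and its pole is the point over $\infty$. So
$z \in M$. The fiber of $M$ over $\lambda$ is $z+\kb$, and $H_\lambda$
fixes it pointwise.

By Maschke's theorem, $M \to \Lambda$ has a $C$-equivariant additive
section. It is unique if $m>1$, since then $\Lambda$ has no trivial
composition factor under $C$. It is $H$-equivariant because $H=CH_\lambda$
for each $\lambda \ne 0$.
\end{proof}

Put $\mathcal{Z}=\{z_\lambda\}$ and $\mathcal{U}=\{u_\lambda\}$. The next
lemma recovers $f$ from $\mathcal{U}$.

\begin{lemma} \label{recognize}
Let $f_0 \in \kb[X]$ have degree $n$, and let $\xi$ be an element of a
separable closure of $E$ with $f_0(\xi)=t$. Suppose that $z \mapsto z^p-z$
maps an additive group $\mathcal{Z}'$ bijectively onto $\mathcal{U}$, and
that $\mathcal{Z}'$ is stable under the absolute Galois group of
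$\kb(\xi)$. Then $f$ and $f_0$ are equivalent over $\kb$.
\end{lemma}

\begin{proof}
The element of $\mathcal{Z}'$ over $u_\lambda$ differs from $z_\lambda$ by
an element of $\F_p$ that depends additively on $\lambda$. So
$\mathcal{Z}'=v\mathcal{Z}$ for some $v \in V$. The stabilizer of
$\mathcal{Z}$ in $G$ contains $H$ and meets $V$ trivially, so it equals
$H$. Hence $vx \in \kb(\xi)$. Comparing degrees over $\kb(t)$ gives
$\kb(vx)=\kb(\xi)$. The two generators have the same pole, so each is a
linear polynomial in the other.
\end{proof}

\subsection{The cyclic case} \label{cyc}

Suppose that $H=C$. Then $X_\lambda=Z/\ker\lambda$ for all $\lambda \ne 0$.
By Lemma \ref{key}, no character of $V$ occurs in $J$, so $Z$ has genus
$0$. Both $m$ and $n$ divide $|I|$, so $I=G$.

Thus $Z$ has a coordinate $z$ on which $V$ acts by translations and $H$
acts by the $m$th roots of unity. The product $\prod_{v \in V}vz$ is a
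separable additive polynomial in $z$, of the form $zg(z^m)$. Up to linear
changes of variable,
\[ x=z^m, \qquad t=(zg(z^m))^m=xg(x)^m. \]
This is case (1) of Theorem \ref{B}.

\subsection{The doubly transitive case} \label{trans}

Suppose that $m=n-1$. Then $C$ is transitive on the nonzero elements of
$\Lambda$, and hence on those of $V$. So $G$ is doubly transitive.

The nonzero $u_\lambda$ are conjugate over $\kb(t)$. By Lemma
\ref{additive}, $t$ is a polynomial of degree $m$ in any one of them. Since
$\mathcal{U}$ is an additive group, after a linear change of $t$ we have
\[
\prod_{u \in \mathcal{U}}(X-u)=\sum_{i=1}^e b_iX^{p^i}-tX,
\qquad b_i \in \kb,\ b_e=1 .
\]
For $0 \le j<e$, define $a_j$ by $a_j^{p^{e-j}}=b_{e-j}$, so that $a_0=1$.
Put $f_0=X^n+\sum_j a_jX^{n-p^j}$. Let $f_0(\xi)=t$ and $w=1/\xi$. Then
$\sum_j a_jw^{p^j}=tw^n-1$.

We use the usual pairing between an additive polynomial and its adjoint
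(cf.\ \cite{Po}). For $u \in \mathcal{U}$, put
\[
\Phi(u)=\sum_{j=0}^{e-1}\ \sum_{i=0}^{e-j-1}\big(a_jw^{p^j}u\big)^{p^i}.
\]
Then
\[
\Phi(u)^p-\Phi(u)=w^n\sum_{i=1}^e b_iu^{p^i}-u\sum_{j=0}^{e-1}a_jw^{p^j}
=w^ntu-u(tw^n-1)=u .
\]
The map $\Phi$ is additive and has coefficients in $\kb(\xi)$. So Lemma
\ref{recognize} applies with $\mathcal{Z}'=\Phi(\mathcal{U})$. This gives
case (2) of Theorem \ref{B}.

\subsection{The dihedral case} \label{dih}

Suppose finally that $H \ne C$ and $m<n-1$. Note that $m>1$, since $H$ and
$C$ have the same orbits on $\Lambda$.

We claim that $C$ is irreducible on $\Lambda$. If not, write
$\Lambda=\Lambda_1\oplus\Lambda_2$ with nonzero $H$-submodules
$\Lambda_i$. Let $h \in H$ fix some nonzero $\lambda_1 \in \Lambda_1$. For
each $\lambda_2 \in \Lambda_2$ there is $c \in C$ with
$h(\lambda_1+\lambda_2)=c(\lambda_1+\lambda_2)$. Then $c$ fixes
$\lambda_1$, so $c=1$. Thus $h$ is trivial on $\Lambda_2$, and by symmetry
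on $\Lambda_1$. This gives $H=CH_{\lambda_1}=C$, a contradiction.

So we may identify $\Lambda$ with $\F_n$, and $C$ with a proper subgroup of
$\F_n^*$ that spans $\F_n$ over $\F_p$. A theorem of McConnel \cite{Mc}
says the following. If a map $h:\F_n \to \F_n$ fixes $0$ and $1$, and all
its difference quotients lie in a given proper subgroup of $\F_n^*$, then
$h$ is a field automorphism. Hence
\[ H=C \rtimes \langle\sigma\rangle, \qquad \sigma\lambda=\lambda^s,
\qquad n=s^d, \quad d \ge 2. \]

As $C$ is normal in $H$, it fixes all $d$ points $\sigma^iP_0$ of $Y$ over
$\infty$. It acts on the polar parts of functions with a simple pole at
$P_0$ through a faithful character $\theta:C \to \kb^*$. At $\sigma^iP_0$
it acts through $\theta\circ\sigma^{-i}$. These $d$ characters are
distinct, because $C$ spans $\F_n$.

Let $y_1$ be the component of $u_1$ in the $\theta$-eigenspace of $C$. Then
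$y_1$ has a simple pole at $P_0$ and no other pole, so $\kb(Y)=\kb(y_1)$.
Now $C$ fixes only the two points $y_1=0,\infty$, and its characters at
these points are inverse to each other. Hence $d=2$ and $m$ divides $s+1$.
Also $\lambda^{s-1}=\sigma\lambda/\lambda$ lies in $C$ for every
$\lambda \ne 0$. Thus $m=s+1$, $H$ is dihedral, and $s>2$.

The function $u_1$ is a linear combination of $y_1$, $1$ and $1/y_1$. The
constant term is zero, since $\sum_{c \in C}cu_1=u_0=0$. So $u_1=y_1+y_2$
with $b:=y_1y_2 \in \kb^*$, and $\sigma$ interchanges $y_1$ and $y_2$. The
coefficient of $y_1$ in $u_\lambda$ is an additive function of $\lambda$
that extends $\theta$. Since $C$ spans $\F_n$, it is a field embedding,
which we treat as an inclusion. After a linear change of $t$, we then have
\begin{equation} \label{dihedral}
u_\lambda=\lambda y_1+\lambda^sy_2, \qquad y_1y_2=b, \qquad
t=y_1^{s+1}+y_2^{s+1}.
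\end{equation}

Choose $w_1,w_2$ in a separable closure of $E$ with
\begin{equation} \label{lang}
w_2^s-w_1=y_1, \qquad w_1^s-w_2=y_2 .
\end{equation}
Put $\xi=w_1w_2$ and $\eta=w_1^{s+1}+w_2^{s+1}$. Expanding the last two
equations of \eqref{dihedral} gives
\[
\eta=\xi^s+\xi-b, \qquad
t=\eta^s+\eta-2\xi^s-\xi D_{s-1}(\eta,\xi^{s+1}).
\]
In other words, $t=bF_{s,a}(\xi/b)$ with $a=b^{s-1}$.

Let $\mathrm{Tr}(X)=X+X^p+\cdots+X^{s/p}$, and put
$z'_\lambda=\mathrm{Tr}(\lambda w_1+\lambda^sw_2)$. By \eqref{lang},
$(z'_\lambda)^p-z'_\lambda=u_\lambda$. An automorphism over $\kb(\xi)$
fixes $\eta$. So it sends $(w_1,w_2)$ to $(cw_1,c^sw_2)$ or
$(cw_2,c^sw_1)$ for some $c$ with $c^{s+1}=1$. It therefore permutes the
$z'_\lambda$. By Lemma \ref{recognize}, $f$ is equivalent to $F_{s,a}$.
This completes the proof of Theorem \ref{B}. \qed

\vspace{2mm}

{\it Remark:} Every $F_{s,a}$ arises in this way. Given $a$, choose $b$
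with $b^{s-1}=a$, let $y_1$ be transcendental, and define the remaining
functions by \eqref{dihedral} and \eqref{lang}. Each nonzero $u_\lambda$
has a simple pole, so $\kb(w_1,w_2)$ has degree $s^2$ over $\kb(y_1)$. It
is the function field of the curve $(w_2^s-w_1)(w_1^s-w_2)=b$. The
translations by $(\mu,\mu^s)$ with $\mu \in \F_{s^2}$, together with the
dihedral group above, generate a group of order $2(s+1)s^2$ with fixed
field $\kb(t)$. By degrees, the dihedral group has fixed field $\kb(\xi)$.
So $F_{s,a}$ has the monodromy group just described. In particular it is
separable, and indecomposable over $\kb$.

\section{The List of Exceptional Polynomials} \label{exc}

We first show that nothing new appears when $\kb$ is replaced by $k$.

\begin{lemma} \label{descent}
In case (1) of Theorem \ref{B}, $f$ is equivalent over $k$ to a subadditive
polynomial $Xg(X)^m$ with $g \in k[X]$. In case (3), $a \in k$ and $f$ is
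equivalent over $k$ to $F_{s,a}$.
\end{lemma}

\begin{proof}
In case (1) with $m=1$, the polynomial $f-f(0)$ is additive. If $m>1$, then
$f$ has a unique finite branch point, and this point has a unique simple
preimage. Both points are $k$-rational. Move them to $0$ and make $f$
monic. Then $f=Xg(X)^m$, with $g$ monic and $Xg(X^m)$ additive. Such a $g$
is unique, so it lies in $k[X]$.

In case (3), let $\kappa(\lambda)=b\lambda^{s+1}$. This is the product of
the two $C$-eigencomponents of $u_\lambda$. The map $\kappa$ induces a
bijection from the set of nonzero $H$-orbits on $\Lambda$ to the set of
roots of $X^{s-1}-a$.

Let $\alpha$ be an automorphism of $E$ that preserves $\kb$, $\kb[x]$ and
$\kb[t]$. It normalizes $V$, $H$ and $C$. By the uniqueness in Lemma
\ref{additive},
\begin{equation} \label{kappa}
\alpha z_\lambda=z_{\alpha\lambda}, \qquad
\alpha(\kappa(\lambda))=\kappa(\alpha\lambda).
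\end{equation}
Letting $\alpha$ run over $\Aut(E/k(x))$ shows that $a \in k$.

An equivalence of $f$ with itself over $\kb$ extends to such an $\alpha$,
acting trivially on $\kb$. By \eqref{kappa}, $\alpha$ preserves each
$H$-orbit on $\Lambda$. By McConnel's theorem, it acts on $\Lambda$ as
$\lambda \mapsto c\lambda^{p^i}$, where $c \in C$ and $s-1$ divides
$p^i-1$. So it agrees on $\Lambda$ with an element of $H$. The $z_\lambda$
generate $E$ over $\kb$, so $\alpha \in H$ and the equivalence is trivial.
Hence the equivalence between $f$ and $F_{s,a}$ is unique, and so it is
defined over $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $A$ is affine, and choose $\phi$ to fix $x$. By Lemma
\ref{second}, $f$ is exceptional if and only if no element of $H\phi$ has
eigenvalue $1$ on $V$. This says that $\phi$ stabilizes no nonzero
$H$-orbit on $V$, or equivalently on $\Lambda$.

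For a subadditive polynomial $Xg(X)^m$, write $x=z^m$ and let $\phi$ fix
$z$. Then $V$ is the group of roots of $Xg(X^m)$, and the nonzero
$H$-orbits correspond to the roots of $g$. So the polynomial is exceptional
if and only if $g$ has no root in $\F_q$. By \eqref{kappa}, $F_{s,a}$ is
exceptional if and only if $X^{s-1}-a$ has no root in $\F_q$.

Now let $f$ be exceptional. Then $A$ is affine by \cite{FGS}, and $G$ is
not doubly transitive by Lemma \ref{second}(2). The result follows from
Theorem \ref{B} and Lemma \ref{descent}.
\end{proof}

Table 1 combines Theorem \ref{A} with the results of \cite{FGS, GZ, GRZ}.
It lists the indecomposable exceptional polynomials over $\F_q$, up to
equivalence over $\F_q$. Here $\ell$ is a prime other than $p$.

\medskip
\centerline{{\sc Table 1} \quad Indecomposable Exceptional Polynomials}
\begin{center}
\begin{tabular}{|c||c|c|} \hline
$f$ & Degree & Conditions \\ \hline \hline
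$X^p$ & $p$ & \\ \hline
$X^\ell$ & $\ell$ & $\ell \nmid q-1$ \\ \hline
$D_\ell(X,a)$ & $\ell$ & $a \ne 0$, $\ell \nmid q^2-1$ \\ \hline
subadditive $Xg(X)^m$ & $p^e$ & indecomposable, $g$ has no root in $\F_q$ \\ \hline
$F_{s,a}$ & $s^2$ & $a \in \F_q^*$ not an $(s-1)$th power \\ \hline
as in \cite{GZ, GRZ} & $p^d(p^d-1)/2$ & $p \le 3$, $d \ge 3$ odd \\ \hline
\end{tabular}
\end{center}
\medskip

\section{Derangements in Cosets of Simple Groups} \label{classical}

The inertia group $I$ is solvable and transitive. So the following result
of Li and Xia restricts the almost simple monodromy groups of polynomials.
It is read off from \cite[Theorem 1.1]{LX} and the tables and propositions
to which that theorem refers, using the exceptional isomorphisms in small
dimension.

\begin{theorem}[Li and Xia] \label{lixia}
Let $B$ be an almost simple primitive group on $\Omega$, with socle $S$,
that has a transitive solvable subgroup. With finitely many exceptions,
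$(S,\Omega)$ is permutation isomorphic to one of the following.
\begin{enumerate}
\item[(a)] $A_d$, $d \ge 7$, on points or on $2$-subsets.
\item[(b)] $PSL(d,r)$, $d \ge 2$, on $1$-spaces.
\item[(c)] $PSU(2d,r)$, $d \ge 2$, on nonsingular $1$-spaces.
\item[(d)] $P\Omega^+(2d,r)$, $d \ge 3$, on the $1$-spaces
$\langle v \rangle$ with $Q(v)=1$.
\item[(e)] $\Omega(2d+1,r)$, $d \ge 1$, on hyperplanes of minus type.
\end{enumerate}
\end{theorem}

Here $Q$ is the quadratic form on the natural module. In (b)--(e), $B$ is
induced by semilinear maps of the natural module, since the other
automorphisms of $S$ move the class of point stabilizers. In (d), we call
an element of $B$ \emph{special} if it preserves each of the two families
of maximal totally singular subspaces.

\begin{prop} \label{cosetbound}
There is an absolute constant $c_0>0$ such that $\delta(S\gamma) \ge c_0$
for all $\gamma \in B$ in cases (a)--(e), except possibly
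\begin{enumerate}
\item in case (d), when $\gamma$ is not special; and
\item in case (e), when $d=1$ and $\delta(S\gamma)=0$.
\end{enumerate}
\end{prop}

In (a) and (b), $S_\omega$ has boundedly many orbits on $\Omega^2$, and
$\gamma$ stabilizes each orbit of $S_\omega$ on $\Omega$. So Lemma
\ref{second} applies. The other cases are treated below.

\subsection{Semilinear isometries}

Let $\tau \in \Aut(\F_r)$ have fixed field $\F_{r_0}$. A
\emph{$\tau$-isometry} of a quadratic space over $\F_r$ is a
$\tau$-semilinear bijection $h$ with $Q(hw)=Q(w)^\tau$. Let $\nu(h)$ be the
$\F_{r_0}$-dimension of its fixed space. Recall that fixed vectors which
are independent over $\F_{r_0}$ are independent over $\F_r$.

When the polar form is nondegenerate, $g \mapsto \rank(g-1) \bmod 2$ is a
homomorphism on the orthogonal group \cite[Chapter 11]{Ta}. We write $SO$
for its kernel.

\begin{lemma} \label{parity}
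Suppose that the polar form is nondegenerate. If $h$ is a $\tau$-isometry
and $g \in SO$, then $\nu(gh) \equiv \nu(h) \pmod 2$.
\end{lemma}

\begin{proof}
Both $g$ and $h$ are $\F_{r_0}$-linear isometries of the form
$\mathrm{Tr}_{\F_r/\F_{r_0}}\circ Q$, whose polar form is nondegenerate.
The rank of $g-1$ over $\F_{r_0}$ is even. Now apply the homomorphism above
over $\F_{r_0}$.
\end{proof}

\subsection{Unitary groups}

In case (c), let $\omega=\langle v \rangle$ and $W'=v^\perp$. Represent
each element of $S_\omega\gamma$ by the semilinear isometry $h$ that fixes
$v$. Let $\tau \in \Aut(\F_{r^2})$ be the associated field automorphism. We
bound the quantity $\beta$ of Lemma \ref{second} from below.

Suppose that $\tau$ has even order, so that its fixed field lies in $\F_r$.
Regard $W'$ as a quadratic space over $\F_r$, with $Q(w)=(w,w)$. Then
$GU(W') \le SO$. The map that applies $\tau$ to the coordinates in an
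orthonormal basis has $\nu=2d-1$. By Lemma \ref{parity}, every $h$ fixes a
nonzero vector $w \in W'$. One of $\langle w \rangle$ and
$\langle v+w \rangle$ is nonsingular, so $\beta=1$.

Suppose that $\tau$ has odd order, with fixed field $\F_{r_0^2}$. The group
$S_\omega$ induces $PGU(W')$ on the $1$-spaces of $W'$. So $\beta$ is at
least the proportion of $\tau$-semilinear isometries of $W'$ that fix a
nonsingular $1$-space. Fix a nonsingular $w \in W'$. By Lemma
\ref{second}(1), this proportion is the average of $1/\chi'(h)$ over those
$h$ with $hw=w$, where $\chi'$ counts fixed nonsingular $1$-spaces of $W'$.

These $h$ are uniformly distributed over a coset of $GU(W'')$, where
$W''=\langle v,w \rangle^\perp$. The orbits of $GU(W'')$ on nonzero vectors
are given by the norm, and $r_0$ of them are stable. So the average number
of nonzero fixed vectors in $W''$ is $r_0$. If there is one such vector,
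there are at least $r_0^2-1$. Hence there is one with probability at most
$r_0/(r_0^2-1) \le 2/3$.

If there is none, then every fixed $1$-space of $W'$ other than
$\langle w \rangle$ lies in $W''$. The average number of fixed nonsingular
$1$-spaces of $W''$ is $1$, so there are six or more with probability at
most $1/6$. Thus $\chi' \le 6$ with probability at least $1/6$, and
$\beta \ge 1/36$.

\subsection{Orthogonal groups}

In case (d), let $\omega=\langle v \rangle$ with $Q(v)=1$. In case (e), let
$\omega$ be the hyperplane $W'$, and let $\langle v \rangle$ be its
orthogonal complement. After scaling $Q$, we may again assume that
$Q(v)=1$. Represent each element of $S_\omega\gamma$ by the $\tau$-isometry
$h$ that fixes $v$.

In (e) with $r$ odd, we identify $\Omega$ with the set of $1$-spaces
spanned by vectors of norm $1$. In (e) with $r$ even, $v$ spans the radical
of the polar form. Then $\Omega$ consists of the hyperplanes
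\[ W'_w=\{y+(y,w)v : y \in W'\}, \]
where $w \in W'$ and $\mathrm{Tr}_{\F_r/\F_2}Q(w)=0$.

Unless we are in (e) with $d=1$, the group $S_\omega$ is transitive on the
nonzero singular vectors $w$ of $v^\perp$ in (d), and of $W'$ in (e)
\cite[\S2.10]{KL}. So the corresponding points $\langle v+w \rangle$, or
$W'_w$, form a stable $S_\omega$-orbit. Hence $\delta(S\gamma)>0$.

Suppose that $r_0 \le 3$. A pair of points of $\Omega$ is given by vectors
$v_1,v_2$ of norm $1$, each determined up to sign. By Witt's theorem, the
linear relations and inner products among $v,v_1,v_2$ determine the
$S_\omega$-orbit of the pair up to boundedly many possibilities. If the
orbit is stable, then $\tau$ fixes these data up to signs. So they are
defined over the fixed field of $\tau^2$, which has at most $9$ elements.
In (e) with $r$ even, the same holds for a pair $(W'_{w_1},W'_{w_2})$,
using the linear relations, norms and inner product of $w_1,w_2$. Thus the
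number of stable orbits on $\Omega^2$ is bounded, and Lemma \ref{second}(3)
applies.

Now suppose that $r_0 \ge 4$. We claim that at least half of the $h$ fix a
vector outside $\langle v \rangle$.

In (d), let $h_0$ apply $\tau$ to the coordinates in a hyperbolic basis.
Then $h_0$ is special and $\nu(h_0)=2d$. If $\gamma$ is special, then
$h \in SO\,h_0$. So $\nu(h)$ is even, and the claim follows.

In (e), write $W'$ as the orthogonal sum of $d-1$ hyperbolic planes and the
field $\F_{r^2}$ with its norm form. Let $h_0$ act on $\F_{r^2}$ by a
generator of $\mathrm{Gal}(\F_{r^2}/\F_{r_0})$ that extends $\tau$, and on
the hyperbolic coordinates by $\tau$. Then $\nu(h_0)=2d-1$. The group
induced by $S_\omega$ on $W'$ is not contained in $SO(W')$. Indeed, for $r$
even it is $O(W')$, and for $r$ odd some element of $S$ sends $v$ to $-v$.
So half of the $h$ restrict to elements of $SO(W')h_0$. By Lemma
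\ref{parity}, each of these fixes a nonzero vector of $W'$. This proves the
claim.

Let $w$ be such a fixed vector. If $\Omega$ is a set of $1$-spaces, note
that $Q$ restricts to an $\F_{r_0}$-valued form on $\F_{r_0}v+\F_{r_0}w$
that represents $1$. It does so at least $r_0-1 \ge 3$ times, so $h$ has a
second fixed point. In (e) with $r$ even, the additive map
$c \mapsto \mathrm{Tr}_{\F_r/\F_2}Q(cw)$ vanishes at some
$c \in \F_{r_0}^*$, and $h$ fixes $W'_{cw}$. So $\beta \ge 1/2$ in either
case. This completes the proof of Proposition \ref{cosetbound}. \qed

\section{Derangements and Value Sets} \label{values}

We now prove Theorem \ref{C}. Let $f$ be separable and indecomposable over
$\F_q$, with $\delta(f)>0$. Since $\delta(f) \ge 1/n!$, we may assume that
$n$ is larger than any given constant. In this section, ``bounded below''
means bounded below by a positive absolute constant. We go through the
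types of primitive group in the O'Nan--Scott theorem \cite{LPS}, as is done
for exceptional polynomials in \cite{FGS}.

\begin{lemma}
If $A$ is affine, then either $\delta(f)$ is bounded below, or $n$ is a
power of $p$ and case (1) or (2) of Theorem \ref{B} holds.
\end{lemma}

\begin{proof}
Suppose that $p \nmid n$. By Lemma \ref{cycles}, $n$ is prime. Then $P=1$,
so $I=V$ and $Y$ has $|H|$ points over $\infty$. Also $Y_\lambda=Y$, so
$|H| \le 2$ by Lemma \ref{key}. Thus $\beta \ge 1/2$ in Lemma \ref{second}.

It remains to treat case (3) of Theorem \ref{B}. Since $\delta(f)>0$, we
may choose $\phi$ to fix $x$ and a nonzero element of $\Lambda$. Identify
$\Lambda$ with $\F_{s^2}$ so that this element is $1$. As $\phi$ normalizes
$C$, it acts as a field automorphism. Replacing $\phi$ by $\sigma\phi$ if
necessary, we may assume that $\sigma \in \langle\phi\rangle$. Then every
$c \in C$ has norm $1$ in the fixed field of $\phi$. By Hilbert's Theorem
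90, $c\phi$ has eigenvalue $1$. Again $\beta \ge 1/2$.
\end{proof}

From now on, the socle of $A$ is $N=S^j$, with $S$ nonabelian simple. We
take $\phi \in N_A(I)$.

Note that $N \le G$. Otherwise $G$ would centralize a transitive minimal
normal subgroup of $A$. Then $G$ would be regular, so $G=I$ would be
solvable, which is impossible. Thus $G\phi$ is a union of cosets of $N$.

\begin{lemma}
If $A$ is almost simple, then $\delta(f)$ is bounded below.
\end{lemma}

\begin{proof}
By Theorem \ref{lixia} and Proposition \ref{cosetbound}, we need only
consider case (d), and case (e) with $d=1$. Write $r=p_0^b$ with $p_0$
prime.

In (d), $n_{p_0}=r^{d-1}$, while the $p_0$-elements of $A$ have order at
most $2dp_0b$. For large $n$, Lemma \ref{cycles}(1) therefore gives
$p=p_0$. Then $|P| \ge r^{d-1}>|A:S|$, so $P \cap S \ne 1$. By the
Borel--Tits theorem, $N_A(I)$ fixes a nonzero totally singular subspace
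$U$. Since $I$ is transitive on $\Omega$, the proper $I$-invariant subspace
$U^\perp$ contains no vector of norm $1$. Hence $U$ is a maximal totally
singular subspace, and $\phi$ is special. So at least half of the
$S$-cosets in $G\phi$ are special, and Proposition \ref{cosetbound} applies
to them.

Now let $S=PSL(2,r)$ and $n=r(r-1)/2$. Some $S$-coset in $G\phi$ contains a
derangement. By Proposition \ref{cosetbound}, it suffices to show that
$|G:S| \le 8$. This is clear if $b \le 2$, so let $b \ge 3$.

The $p_0$-elements of $A$ have order at most $p_0b$, and
$n_{p_0} \ge r/2$. So again $p=p_0$. By Zsigmondy's theorem and Lemma
\ref{cycles}(1), $T$ contains an element $c$ whose order is a primitive
prime divisor of $p^b-1$. This prime exceeds $b$, so $c \in S$. An element
of $A$ that centralizes $c$ induces a field automorphism of order at most
$2$. Since $P=C_P(c)[P,c]$ and $[P,c] \le S$, we get $|SI:S| \le 4$.

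The group $G/S$ is abelian. So $Z/SI \to \mathbb{P}^1$ is a Galois cover,
of degree $w$ say, and it is unramified over $\infty$. For $y \in \kb$, let
$e_y$ and $d_y$ be the ramification index and different exponent of
$Z \to \mathbb{P}^1$ over $t=y$. The Riemann--Hurwitz formula for $Z/SI$
and the transitivity of the different give
\[ \sum_y d_y/e_y \ge 2-2/w. \]
For $1 \ne g \in A$ we have $|g^S \cap A_\omega| \le |S_\omega|$, and so
$\chi(g) \le |C_S(g)| \le r^{3/2} \le n/4$. Let $G_{y,i}$ be the
ramification groups at a point over $y$. The conductor formula for the
permutation character gives
\[
n>\deg f'=\sum_y\frac{1}{e_y}\sum_{i \ge 0}\ \sum_{1 \ne g \in G_{y,i}}
(n-\chi(g)) \ge \frac{3n}{4}\sum_y \frac{d_y}{e_y}.
\]
Hence $w \le 2$, and $|G:S| \le 8$.
\end{proof}

\begin{lemma}
If $A \le \Sym(\Delta) \wr S_h$ in its product action on
$\Omega=\Delta^h$, with $h \ge 2$, then $|\Delta|$ is a power of $p$, or
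$h=2$ and $|\Delta|$ is twice a power of $p$. If $A$ is of product or
twisted wreath type, then $\delta(f)$ is bounded below.
\end{lemma}

\begin{proof}
Let $\ell \ne p$ be a prime with $|\Delta|_\ell=\ell^i>1$. A Sylow
$\ell$-subgroup of $\Sym(\Delta)$ has an orbit of length $\ell^i$. So every
$\ell$-element of the wreath product has a cycle of length at most
$\ell^ih$. By Lemma \ref{cycles}(1), $\ell^{ih} \le \ell^ih$. This forces
$\ell^i=h=2$, and proves the first assertion.

Since $|S|$ has at least three prime divisors, $|\Delta|$ is not a power of
$|S|$. This excludes twisted wreath products and products of diagonal
groups. So $A \le B \wr S_j$, where $B$ is almost simple and primitive on
$\Delta$ with socle $S$.

Fix a coset of $N$ in $A$ and one of its cycles on the coordinates. The
corresponding cycle product is uniformly distributed over a coset of $S$ in
$B$. If the cycle product is a derangement on $\Delta$, then the element is
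a derangement on $\Omega$. Hence
\[ \delta(f) \ge \min_{\gamma \in B}\delta(S\gamma). \]

The stabilizer in $I$ of the first coordinate is transitive on $\Delta$.
Indeed, if $\Delta_1$ is one of its orbits, then the points of $\Omega$ all
of whose $I$-translates have first coordinate in $\Delta_1$ form a nonempty
$I$-invariant set. So Theorem \ref{lixia} applies to $B$. With finitely
many exceptions, the degree in cases (c)--(e) is a product of two coprime
integers greater than $2$, which is impossible. Cases (a) and (b) are
covered by Proposition \ref{cosetbound}.

This leaves finitely many $B$. As $n$ is large, we have $j>2$, and so
$|\Delta|$ is a prime power. By \cite{Gu1}, either $S$ is doubly transitive
on $\Delta$, or it is $PSU(4,2)$ with subdegrees $1,10,16$. By Lemma
\ref{second}(2), the minimum above is positive in each of these finitely
many cases.
\end{proof}

\begin{lemma}
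If $A$ is of simple diagonal type, then $\delta(f)$ is bounded below.
\end{lemma}

\begin{proof}
Here $\Omega$ is the set of cosets of the diagonal subgroup of $S^j$. Let
$\ell \ne p$ be an odd prime dividing $|S|$, and let $c$ be as in Lemma
\ref{cycles}(1). By Sylow's theorem, after conjugating $c$ in the full
diagonal group, we may assume that $c \in L^jL_0$. Here $L$ is a Sylow
$\ell$-subgroup of $S$, and $L_0 \le \Aut(S) \times S_j$ normalizes $L^j$.

Then $c$ preserves the image of $L^j$ in $\Omega$. This set has size
$n_\ell$, so it is a single cycle of $c$. Therefore $c$ induces an affine
map with a single cycle on the vector space $(L/\Phi(L))^j$ modulo its
diagonal. By Lemma \ref{cycles}(2), $j=2$.

Identify $\Omega$ with $S$. An element that normalizes both factors of $N$
acts as $y \mapsto \alpha_1^{-1}y\alpha_2$, where $\alpha_1$ and $\alpha_2$
lie in the same coset of $S$ in $\Aut(S)$. It has a fixed point if and only
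if $\alpha_1$ and $\alpha_2$ are $S$-conjugate. Given $\alpha_1$, this has
probability $1/|C_S(\alpha_1)|$. That is at most $1/2$, since $S$ has no
fixed-point-free automorphism \cite{Ro}. So $\delta(f) \ge 1/4$, unless $G$
normalizes both factors and $\phi$ interchanges them.

In that case the two projections $I_1,I_2$ of $I$ are conjugate in
$\Aut(S)$. Since $I$ is transitive, $SI_1=I_1I_2$. Kazarin \cite{Ka} proved
that, with finitely many exceptions, a nonabelian composition factor of a
product of two solvable groups is of the form $PSL(2,r)$. So we may assume
that $S=PSL(2,r)$.

The two projections of the cyclic group $T$ have the same order, so both
are faithful. Thus $\Aut(S)$ has an element of order
$|T| \ge |S|_{p'} \ge r(r-1)/2$. But element orders in $\Aut(S)$ are at
most $(r+1)\log_2 r$. So $r$ is bounded, contrary to our assumption on $n$.
\end{proof}

The four lemmas of this section together prove Theorem \ref{C}.

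\vspace{2mm}

{\it Remark:} Neither family can be omitted from Theorem \ref{C}. Let
$\F_r \subseteq \F_q$. The subadditive polynomial $X(X-1)^{r-1}$ has
$\delta=1/r$.

Next take $f=X^{r^2}+X^{r^2-1}+X^{r^2-r}$. It is wildly ramified over $0$,
so it is not equivalent to a subadditive polynomial. The reciprocals of the
roots of $f(X)-t$ are the solutions of $tw^{r^2}-w^r-w=1$. Hence
$A \le AGL(2,r)$, and the linear part of $I$ is a Singer cycle. So $G$ is
doubly transitive and its linear part contains the scalars. A $2 \times 2$
matrix has at most two eigenvalues, so Lemma \ref{second} gives
$0<\delta(f) \le 2/(r-1)$.

\begin{thebibliography}{GRZ}

\bibitem[C1]{C1} S. D. Cohen, The distribution of polynomials over finite
fields, \emph{Acta Arith.} 17 (1970), 255--271.

\bibitem[C2]{C2} S. D. Cohen, Exceptional polynomials and the reducibility
of substitution polynomials, \emph{Enseign. Math.} 36 (1990), 53--65.

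\bibitem[CM]{CM} S. D. Cohen and R. W. Matthews, A class of exceptional
polynomials, \emph{Trans. Amer. Math. Soc.} 345 (1994), 897--909.

\bibitem[Di]{Di} L. E. Dickson, The analytic representation of
substitutions on a power of a prime number of letters with a discussion of
the linear group, \emph{Ann. of Math.} 11 (1896/97), 65--120.

\bibitem[FGS]{FGS} M. D. Fried, R. Guralnick and J. Saxl, Schur covers and
Carlitz's conjecture, \emph{Israel J. Math.} 82 (1993), 157--225.

\bibitem[FG1]{FG1} J. Fulman and R. Guralnick, Bounds on the number and
sizes of conjugacy classes in finite Chevalley groups with applications to
derangements, \emph{Trans. Amer. Math. Soc.} 364 (2012), 3023--3070.

\bibitem[FG2]{FG2} J. Fulman and R. Guralnick, Derangements in finite
classical groups for actions related to extension field and imprimitive
subgroups and the solution of the Boston--Shalev conjecture, \emph{Trans.
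Amer. Math. Soc.} 370 (2018), 4601--4622.

\bibitem[Gu1]{Gu1} R. Guralnick, Subgroups of prime power index in a simple
group, \emph{J. Algebra} 81 (1983), 304--311.

\bibitem[Gu2]{Gu2} R. Guralnick, Monodromy groups of coverings of curves,
in \emph{Galois groups and fundamental groups}, MSRI Publ. 41, 2003, 1--46.

\bibitem[GM]{GM} R. Guralnick and P. M\"uller, Exceptional polynomials of
affine type, \emph{J. Algebra} 194 (1997), 429--454.

\bibitem[GRZ]{GRZ} R. Guralnick, J. Rosenberg and M. Zieve, A new family of
exceptional polynomials in characteristic two, \emph{Ann. of Math.} 172
(2010), 1361--1390.

\bibitem[GS]{GS} R. Guralnick and J. Saxl, Monodromy groups of polynomials,
in \emph{Groups of Lie type and their geometries}, LMS Lecture Note Ser.
207, 1995, 125--150.

\bibitem[GW]{GW} R. Guralnick and D. Wan, Bounds for fixed point free
elements in a transitive group and applications to curves over finite
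fields, \emph{Israel J. Math.} 101 (1997), 255--287.

\bibitem[GZ]{GZ} R. Guralnick and M. Zieve, Polynomials with PSL(2)
monodromy, \emph{Ann. of Math.} 172 (2010), 1315--1359.

\bibitem[KR]{KR} E. Kani and M. Rosen, Idempotent relations and factors of
Jacobians, \emph{Math. Ann.} 284 (1989), 307--327.

\bibitem[Ka]{Ka} L. S. Kazarin, On groups which are the product of two
solvable subgroups, \emph{Comm. Algebra} 14 (1986), 1001--1066.

\bibitem[KL]{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure
of the finite classical groups}, LMS Lecture Note Ser. 129, 1990.

\bibitem[LZ]{LZ} H. W. Lenstra and M. Zieve, A family of exceptional
polynomials in characteristic three, in \emph{Finite fields and
applications}, LMS Lecture Note Ser. 233, 1996, 209--218.

\bibitem[LX]{LX} C. H. Li and B. Xia, Factorizations of almost simple
groups with a solvable factor, and Cayley graphs of solvable groups,
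\emph{Mem. Amer. Math. Soc.} 279 (2022), no. 1375.

\bibitem[LPS]{LPS} M. Liebeck, C. Praeger and J. Saxl, On the O'Nan--Scott
theorem for finite primitive permutation groups, \emph{J. Austral. Math.
Soc. Ser. A} 44 (1988), 389--396.

\bibitem[Mc]{Mc} R. McConnel, Pseudo-ordered polynomials over a finite
field, \emph{Acta Arith.} 8 (1963), 127--151.

\bibitem[Mu]{Mu} P. M\"uller, New examples of exceptional polynomials,
\emph{Contemp. Math.} 168 (1994), 245--249.

\bibitem[Po]{Po} B. Poonen, Fractional power series and pairings on
Drinfeld modules, \emph{J. Amer. Math. Soc.} 9 (1996), 783--812.

\bibitem[Ro]{Ro} P. Rowley, Finite groups admitting a fixed-point-free
automorphism group, \emph{J. Algebra} 174 (1995), 724--727.

\bibitem[Ta]{Ta} D. E. Taylor, \emph{The geometry of the classical groups},
Heldermann, Berlin, 1992.

\bibitem[Z]{Z} M. Zieve, Exceptional polynomials, Section 8.4 of
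\emph{Handbook of finite fields}, CRC Press, 2013.

\end{thebibliography}

\end{document}
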